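\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\HM}{\mathit{HM}}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\HFKh}{\widehat{\mathit{HFK}}}
\newcommand{\CFK}{\mathcal{CFK}}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
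\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\SL}{SL}

\title{Infinite families of exotic slice disks from roll-spinning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a knot whose mod~2 basepoint moving map is non-trivial and whose integral knot Floer homology has no 2-torsion. Every alternating knot that is not a torus knot has these properties. We show that the Whitehead doubles of the roll-spun slice disks of $-K \# K$ are pairwise exotic, and remain so after connected sums with 2-knots.

For the same knots, we show that Gompf's swallow-follow twist defines an infinite order cork. The proof computes the action of rolling on a monopole Floer group in characteristic zero.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns knots in $S^3$ that bound infinitely many slice disks in $D^4$ that can be told apart smoothly, but not topologically. All our isotopies of slice disks fix $S^3$ pointwise. Two disks are \emph{exotic} if they are topologically but not smoothly isotopic. They are \emph{stably isotopic} if they become smoothly isotopic after connected sums with 2-knots.

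Roll-spinning a knot $K$ gives slice disks $D_l$ of $-K \# K$ for $l \in \Z$. Juh\'asz and Zemke~\cite{JZ} showed that the knot Floer invariant of $D_l$ is the $l$-th power of Sarkar's basepoint moving map $1 + \Phi\Psi$ on $\HFKh(K;\F_2)$; see~\cite{Sarkar}. This only sees the parity of~$l$. Assuming that Sarkar's formula lifts to the integers, they deduced that no two of the $D_l$ are stably isotopic when $K$ is alternating and satisfies a condition on its Alexander polynomial \cite[Theorem~5.4]{JZ}. The fundamental group has since been shown to obstruct stable isotopy, by Miller and Powell~\cite{MP}, and Meier and Miller~\cite{MM} used it to distinguish several infinite families. Such arguments are topological, so they cannot detect exotic disks.

Guth, Hayden, Kang, and Park~\cite{GHKP} proved that Whitehead doubling erases the topological difference between two slice disks, but preserves any difference between their knot Floer invariants. In particular, $\Wh(D_0)$ and $\Wh(D_1)$ are exotic whenever $\Phi\Psi \neq 0$. They also distinguished all the disks $\Wh(D_l)$ when $K$ is the figure-eight knot. For this, they built on a construction of Gompf~\cite{Gompf17} that is specific to certain double twist knots.

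We distinguish the whole family for every knot $K$ such that
\begin{equation}\label{eq:star}
\Phi\Psi \neq 0 \text{ on } \HFKh(K;\F_2), \text{ and } \HFKh(K;\Z) \text{ has no 2-torsion.} \tag{$*$}
\end{equation}
Our main result is Theorem~\ref{thm:disks}. It states that, if $K$ satisfies \eqref{eq:star} and $k \ge 1$, then the iterated Whitehead doubles $\Wh^k(D_l)$ for $l \in \Z$ are topologically isotopic and have diffeomorphic complements, but no two are stably isotopic. No integral lift of the link Floer TQFT is assumed. By Corollary~\ref{cor:examples}, the theorem applies to every alternating knot that is not a torus knot, and so to all the knots in \cite[Theorem~5.4]{JZ}. It also applies to every connected sum of two or more non-trivial alternating knots or torus knots.

The same argument applies to corks. To a knot $K$ and an integer $m \neq 0$, Gompf~\cite{Gompf17} associated a contractible 4-manifold $C(K,m)$ and a diffeomorphism $f$ of its boundary. For a family of double twist knots, he proved that no non-zero power of $f$ extends over $C(K,m)$, and he asked for which other knots this holds. It fails for torus knots when $|m| = 1$, by Ray and Ruberman~\cite{RR}. Dai, Mallick, and Zemke~\cite{DMZ} found many more knots for which $f$ itself does not extend, but their invariants are defined over $\F_2$ and do not detect infinite order. We prove in Theorem~\ref{thm:corks} that $(C(K,m),f)$ is an infinite order cork whenever $K$ satisfies~\eqref{eq:star}. For $|m|=1$, this settles Gompf's question for alternating knots.

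We work with a monopole Floer group $V$ in characteristic zero, which is a version of the knot homology of Kronheimer and Mrowka~\cite{KM10}. As in~\cite{Gompf17}, we view rolling as a torus surgery. A relative form of the formula of Morgan, Mrowka, and Szab\'o~\cite{MMS} then shows that rolling $l$ times acts on $V$ by $\pm(1 + l\,\Omega)$ for some endomorphism~$\Omega$. The central step is Theorem~\ref{thm:rank}, which says that
\[
\rk(\Omega \bmod 2) = \rk(\Phi\Psi).
\]
The isomorphism between Heegaard Floer and monopole Floer homology is not known to respect cobordism maps, so it cannot be applied to $\Omega$ directly. Instead, we express the rank of $\Omega$ in terms of the actions of $U$ and $H_1$ on the Floer homology of four closed 3-manifolds. The isomorphism does respect these actions.

We do not reach all non-torus knots. Our argument says nothing when $\Phi\Psi = 0$, which includes the hyperbolic L-space knots. The assumption on 2-torsion enters only through Lemma~\ref{lem:free}.

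\section{Roll-spun slice disks and their Whitehead doubles}

Let $E$ be the exterior of $K$, with meridian $\mu$ and longitude $\lambda$. For $c \in H_1(\partial E)$, the \emph{torus twist} $f_c$ is supported in a collar $\partial E \times [0,1]$, and translates $\partial E \times \{s\}$ by $sc$. The \emph{rolling} diffeomorphism is $r = f_\lambda$.

\begin{define}
Let $(D^3,a)$ be the ball-arc pair obtained by puncturing $(S^3,K)$, and identify the exterior of $a$ with $E$. Choose an isotopy $\phi_t$ of $D^3$ relative to $\partial D^3$ from the identity to $r^l$. Define a diffeomorphism of $I \times D^3 \approx D^4$ by $\Theta_l(t,x) = (t,\phi_t(x))$. The \emph{$l$-roll-spun} slice disk is $D_l = \Theta_l(I \times a)$; see \cite[Section~3]{JZ}.
\end{define}

Write a tubular neighborhood of a slice disk $D$ as $D^2 \times D^2$, with $D = D^2 \times \{0\}$. The Whitehead curve in $\partial D^2 \times D^2$ is unknotted in $\partial(D^2 \times D^2)$, and $\Wh(D)$ is the standard disk that it bounds in $D^2 \times D^2$. Either sign of the clasp is allowed, but we use the same sign when we iterate. We set $\Wh^0(D) = D$.

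Thus $\Wh^k(D)$ is a disk $\Delta_k \subset D^2 \times D^2$ that does not depend on $D$. Let $H_k$ be its exterior in $D^2 \times D^2$, with attaching region $D^2 \times \partial D^2$. Then $H_0$ is a collar, and $H_k$ for $k \ge 1$ is a Casson tower of height $k$ with one kink at each level \cite[Section~6.1]{GS}. All the kinks have the same sign. For a 2-knot $S$, let $H_{k,S}$ be the exterior of $\Delta_k \# S$. It is obtained from $H_k$ by replacing a neighborhood of a meridian of $\Delta_k$ with the exterior of~$S$.

\begin{define}
Let $H$ be a 4-manifold with a framed attaching circle in its boundary. We form $C(H)$ by attaching $H$ to $I \times E$ along $\{1/2\} \times \mu \subset I \times \partial E$ with the product framing. Let $f$ be the diffeomorphism of $\partial C(H)$ that equals $r$ on $\{1\} \times E$ and is the identity elsewhere.
\end{define}

If $H$ is an $m$-framed 2-handle, then $(C(H),f)$ is Gompf's pair $(C(K,m),f)$. If $H = H_{k,S}$, then $C(H)$ is the exterior of $\Wh^k(D_0) \# S$.

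\begin{lem}\label{lem:top}
For fixed $k$, the disks $\Wh^k(D_l)$ have diffeomorphic complements. They are topologically isotopic if $k \ge 1$. If $\Wh^k(D_l) \# S$ and $\Wh^k(D_{l'}) \# S'$ are smoothly isotopic, then there is a diffeomorphism $C(H_{k,S}) \to C(H_{k,S'})$ that restricts to $f^{l-l'}$ on the boundary.
\end{lem}

\begin{proof}
The map $\Theta_l$ is the identity near $-K \# K$, and takes $\Wh^k(D_0)$ to $\Wh^k(D_l)$. This gives the first claim.

For $k \ge 1$, the attaching circle of $H_k$ is null-homotopic in $H_k$, and $\mu$ normally generates $\pi_1(E)$. Hence $\pi_1(C(H_k)) \cong \pi_1(H_k) \cong \Z$. Two slice disks of the same knot whose complements have fundamental group $\Z$ are topologically isotopic, by Conway and Powell \cite[Theorem~1.2]{CP}.

Finally, let $g$ be the end of the given isotopy. Then $\Theta_{l'}^{-1} g \Theta_l$ takes $\Wh^k(D_0) \# S$ to $\Wh^k(D_0) \# S'$, and restricts to $r^{l-l'}$ on $S^3$. The group of diffeomorphisms of $D^2$ relative to its boundary is connected, and $\pi_2(\mathrm{SO}(2)) = 0$. We can therefore assume that this map respects the product neighborhoods of the two disks, and restrict it to their exteriors.
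\end{proof}

\section{Background on monopole Floer homology}

Let $\cO$ be the localization of the group ring $\Z[\R]$ at the prime ideal $(2)$, and write $t^x$ for the group elements. It is a discrete valuation ring with uniformizer $2$, in which $t - t^{-1}$ is a unit. We denote its residue field by $\bK$ and its field of fractions by $\bL$.

For a 1-cycle $\eta$ in a closed 3-manifold $Y$, we write $\HM(Y;\Gamma_\eta)$ for the group $\widehat{\HM}_\bullet(Y;\Gamma_\eta)$ of~\cite{KM07}, summed over all $\mathrm{Spin}^c$ structures and taken over $\cO$, $\bK$, or $\bL$. We omit $\Gamma_\eta$ if $\eta = 0$. In that case, $\gamma \in H_1(Y)$ acts by a map $A_\gamma$.

A cobordism with a 2-chain $\nu$ induces a map, which we consider up to sign. Adding a closed cycle $\xi$ to $\nu$ multiplies the contribution of a $\mathrm{Spin}^c$ structure $\mathfrak{s}$ by $t^{\langle c_1(\mathfrak{s}),\xi\rangle}$. By the adjunction inequality, this has no effect if $\xi$ is a linear combination of tori in the boundary. We use the following four facts.

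\begin{enumerate}
\item[(F1)] Let $\eta$ lie in the complement of a framed knot. Over $\bK$, the 2-handle cobordisms between the surgeries of slopes $\infty \to p \to p+1 \to \infty$, with the chains $I \times \eta$, induce an exact triangle \cite[Theorem~5.12]{KMOS}. The composite of two consecutive cobordisms is the blow-up of the third one turned around \cite[Section~5]{KMOS}.

\item[(F2)] Blowing up a cobordism and adding the exceptional sphere to $\nu$ multiplies the map by
\[
u = \sum_{j \in \Z} t^{2j+1}U^{j(j+1)/2};
\]
see \cite[Section~39.3]{KM07}. This is a unit of $\bK[[U]]$.

\item[(F3)] Call $(Y,\eta)$ \emph{admissible} if some class in $H^1(Y;\Z)$ takes the value $1$ on $\eta$. Then $\overline{\HM}_\bullet(Y;\Gamma_\eta) = 0$, so $\HM(Y;\Gamma_\eta)$ is finitely generated over $\cO$. The gluing formalism extends to manifolds with several boundary components, all admissible, and has the following consequences \cite[Sections~2.5, 2.6, and~3]{KM10}.
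\begin{enumerate}
\item If $\eta = \{\mathrm{pt}\} \times \partial D^2$, then $\HM(T^2 \times \partial D^2;\Gamma_\eta) \cong \cO$, generated by the relative invariant of $T^2 \times D^2$.
\item Suppose that a non-separating 3-torus in a cobordism between admissible pairs meets $\nu$ in a primitive circle. Cut along it, and fill in two copies of $T^2 \times D^2$ so that this circle bounds disks. This changes the map by a unit of $\cO$.
\item Suppose that $Y_i$ contains a torus meeting $\eta_i$ once, for $i \in \{1,2\}$. Then the excision cobordism from $Y_1 \sqcup Y_2$ to a connected 3-manifold induces an isomorphism.
\end{enumerate}

\item[(F4)] Over $\Z$ or $\F_2$, there is an isomorphism between $\HF^-(Y)$ and $\widehat{\HM}_*(Y)$ that intertwines the actions of $U$ and $H_1(Y)/\mathrm{Tors}$, whenever these groups are supported in torsion $\mathrm{Spin}^c$ structures. This is due to Kutluhan, Lee, and Taubes~\cite{KLT}.
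\end{enumerate}

\begin{lem}\label{lem:lift}
Consider a cobordism map, or a map into a direct sum whose components are cobordism maps. If it is an isomorphism over $\bK$, then it is an isomorphism over~$\cO$.
\end{lem}

\begin{proof}
Multiplication by $2$ is bijective on the homology of the mapping cone over $\cO$. This homology is an extension of the kernel by the cokernel, and both are finitely generated over $\cO[[U]]$. By Nakayama's lemma, first the kernel and then the cokernel vanishes.
\end{proof}

\section{The action of rolling on monopole Floer homology}

Let $B_0 \cup B_1 \cup B_2$ be the Borromean rings, and let $m_i$ be a meridian of $B_i$. We write $Q_{p,q}$ for the image of $B_0$ after $p$-surgery on $B_1$ and $q$-surgery on $B_2$. This is an unknot if $p$ or $q$ is $\infty$. Furthermore, $Q_{1,1}$ is the right-handed trefoil, $Q_{-1,-1}$ is the left-handed trefoil, and $Q_{1,-1}$ is the figure-eight knot.

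Fix an integer $n$ so large that the large surgery formula \cite[Section~4]{OS04} applies to all the connected sums below. Let $Y_{p,q}$ be the result of $n$-surgery on $K \# Q_{p,q}$. Then $Y_{\infty,\pm 1} = S^3_n(K)$. Our identifications with $S^3_n(K)$ are always the identity on $E$, so they are unique up to isotopy.

The exterior of $Q_{0,0}$ is $S^1 \times \Sigma$, where $\Sigma$ is a once-punctured torus. Hence
\[
Y := Y_{0,0} = E \cup (S^1 \times \Sigma),
\]
where the $S^1$ factor is glued to $\mu$, and $\partial\Sigma$ is glued to $c := \lambda + n\mu$. The curves $m_1$ and $m_2$ lie on copies of $\Sigma$, and their projections to $\Sigma$ meet once. Surgery on $m_i$ with the framing given by $\Sigma$ changes the slope on $B_i$ to $\infty$. The torus $F = S^1 \times m_2$ meets $m_1$ once, so $(Y,m_1)$ is admissible.

\begin{define}
Let $V = \HM(Y;\Gamma_{m_1})$, taken over $\cO$. We write $r_*$ for the automorphism of $V$ induced by $r$.
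\end{define}

\begin{lem}\label{lem:iso}
Let $\eta$ be $m_1$ or $m_1 + m_2$. The cobordisms $Y_{0,-1} \to Y_{0,0} \to Y_{0,1}$ induce isomorphisms on $\HM(\,\cdot\,;\Gamma_\eta)$ over both $\bK$ and $\cO$. The same holds with the roles of $B_1$ and $B_2$ exchanged.
\end{lem}

\begin{proof}
By (F1) and Lemma~\ref{lem:lift}, it suffices to show that $\HM(Y_{0,\infty};\Gamma_\eta) = 0$ over $\bK$. Here $B_1$ is a split unknot, and $\eta$ is homologous to its meridian. In the exact triangle for this unknot, the map from slope $\infty$ to slope $-1$ is multiplication by the unit $u$, by (F2). So the term of slope $0$ vanishes.
\end{proof}

\begin{lem}\label{lem:free}
If $\HFKh(K;\Z)$ has no 2-torsion, then $V$ is a free $\cO$-module of finite rank. Consequently, $V/2V$ is the group $\HM(Y;\Gamma_{m_1})$ over $\bK$.
\end{lem}

\begin{proof}
We use the local system of $m_1 + m_2$, and first work over $\bK$. Consider the cobordism maps
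\[
\HM(Y_{0,-1}) \xrightarrow{\ g_1\ } \HM(Y_{1,-1}) \xrightarrow{\ g_2\ } \HM(Y_{1,0}), \qquad
g_3 \colon \HM(Y_{1,-1}) \to \HM(Y_{\infty,-1}).
\]
Attaching the two handles in the opposite order, we see that $g_2g_1$ is an isomorphism by Lemma~\ref{lem:iso}. In particular, $g_1$ is injective, so (F1) shows that $g_3$ is surjective with kernel $\im g_1$. Hence $(g_2,g_3)$ is an isomorphism, and this remains true over $\cO$ by Lemma~\ref{lem:lift}.

The curve $m_2$ is null-homologous in $Y_{0,-1}$. So Lemma~\ref{lem:iso} identifies the target of $g_2$ with $V$. Local systems on rational homology spheres are trivial, and we obtain
\[
\HM(S^3_n(K \# 4_1)) \cong V \oplus \HM(S^3_n(K))
\]
over $\cO$.

On the other hand, the knot Floer complex of $4_1$ over $\Z[\cU,\cV]$ is the sum of a single generator and the Koszul complex on $(\cU,\cV)$. The K\"unneth and large surgery formulas~\cite{OS04} give
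\[
\HF^-(S^3_n(K \# 4_1);\Z) \cong \HFKh(K;\Z) \oplus \HF^-(S^3_n(K);\Z).
\]
The 2-primary torsion subgroups here are finite. By (F4), we can compare the lengths of the $\cO$-torsion submodules in the two formulas, and we find that $V$ has no torsion. The last claim follows from the universal coefficient theorem.
\end{proof}

For the rest of this section and the next, we assume that $\HFKh(K;\Z)$ has no 2-torsion.

Push $c$ into the interior of $\Sigma$, and let $T = \{1/2\} \times S^1 \times c \subset I \times Y$. Write $\partial N(T) = T^3$, and let $\delta \in H_1(T^3)$ be the meridian of $T$. For a primitive class $\gamma \in H_1(T^3)$, let $W_\gamma$ be obtained by regluing $N(T)$ so that $\gamma$ bounds a disk. We give $W_\gamma$ the chain $I \times m_1$.

\begin{prop}\label{prop:linear}
For a suitable choice of sign, the map $\Omega = \pm\HM(W_c)$ satisfies
\[
r_*^l = \pm(1 + l\,\Omega)
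\]
for every $l \in \Z$. Furthermore, $\Omega^2 \equiv 0 \pmod 2$.
\end{prop}

\begin{proof}
Rotating the $S^1$ factor of $S^1 \times \Sigma$ gives an isotopy from $f_\mu$ to the identity, during which $m_1$ sweeps out the torus $S^1 \times m_1$. So $f_\mu$ acts on $V$ by $\pm 1$, and $r_* = \pm(f_c)_*$. For a suitable orientation of $\delta$, the mapping cylinder of $f_c^l$ is $W_{\delta + lc}$. It therefore suffices to show that $\HM(W_\gamma)$ agrees up to sign with a linear function of $\gamma$. For closed manifolds, this is the formula of~\cite{MMS}. We now derive the relative version.

Let $\psi_\gamma \in \widehat{\HM}_*(T^3;\Z)$ be the relative invariant of the filling by $T^2 \times D^2$ in which $\gamma$ bounds a disk. These elements all lie in one graded piece $A$, and $A \cong \Z^3$ by \cite[Section~3.10]{KM07}. The group $\SL_3(\Z)$ acts on $A$, and $\psi_{g\gamma} = \pm g\psi_\gamma$.

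The representation $A \otimes \Q$ is the standard one, its dual, or trivial. Indeed, every finite-dimensional complex representation of $\SL_3(\Z)$ is a sum of tensor products of algebraic representations and representations with finite image~\cite{Steinberg}. A finite image in $\mathrm{GL}_3(\Q)$ is solvable, and hence trivial as $\SL_3(\Z)$ is perfect.

The stabilizer of $\delta$ fixes $\psi_\delta$ up to sign. It preserves no line in the dual representation, and only the line of $\delta$ in the standard one. Moreover, reflecting both $T^2$ and $D^2$ reverses the homology orientation of $T^2 \times D^2$, and so sends $\psi_\delta$ to $-\psi_\delta$. Thus either $\psi_\delta = 0$, or $A \otimes \Q$ is standard and $\psi_\delta$ is a multiple of $\delta$. In both cases, $\psi_\gamma$ is linear in $\gamma$ up to sign.

As $V$ is free, we may pass to $\bL$. View $\HM(W_\gamma)$ as an element of the Floer homology of $-Y \sqcup Y$, and attach to $W_\gamma$ the excision cobordism for the two copies of $F$. The result has connected boundary, and its relative invariant is the image of $\HM(W_\gamma)$ under the isomorphism of (F3)(c). By the composition law, this invariant is also the image of $\psi_\gamma$ under the map induced by the complement of $N(T)$, which does not depend on $\gamma$. This proves linearity.

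Finally, $(1+\Omega)^2 = \pm(1+2\Omega)$ gives $\Omega^2 \equiv 0 \pmod 2$.
\end{proof}

We now factor $\Omega$. Let
\[
\alpha \colon \HM(Y_{0,-1};\Gamma_{m_1}) \to \HM(S^3_n(K)), \qquad
\beta \colon \HM(S^3_n(K)) \to \HM(Y_{0,1};\Gamma_{m_1})
\]
be induced by the cobordisms $Y_{0,-1} \to Y_{\infty,-1}$ and $Y_{\infty,1} \to Y_{0,1}$. Here we trivialize $\Gamma_{m_1}$ on $S^3_n(K)$ using the meridian disk of $B_1$.

\begin{prop}\label{prop:factor}
Under the isomorphisms of Lemma~\ref{lem:iso}, the map $\Omega$ is a unit multiple of $\beta\alpha$.
\end{prop}

\begin{proof}
We have $W_c = (I \times E) \cup (S^1 \times G)$, where $G$ is obtained from $I \times \Sigma$ by surgery on $c$ with the framing given by $\Sigma$. As a cobordism, $G$ compresses $\Sigma$ along $c$ to $D^2 \sqcup \widehat{\Sigma}$, where $\widehat{\Sigma}$ is a torus, and then reverses this compression. The 3-torus $S^1 \times \widehat{\Sigma}$ is non-separating in $W_c$, and meets the chain in $m_1$. Apply (F3)(b) to it.

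The resulting cobordism is a composite $Y \to S^3_n(K) \to Y$, whose second half is the first half turned around. The first half is $I \times E$ together with the product of $S^1$ and the compression of $\Sigma$ along $m_1$. So it consists of a 2-handle along $m_1$, which leads to $Y_{\infty,0}$, and a 3-handle along the sphere obtained by compressing $S^1 \times m_1$.

Precompose with $Y_{0,-1} \to Y$. The belt circle of this 2-handle is $m_2$, which meets $S^1 \times m_1$ once. Hence it cancels the 3-handle, and we are left with $Y_{0,-1} \to Y_{\infty,-1}$. Dually, the 2-handle of $Y \to Y_{0,1}$ cancels the 1-handle of the second half, leaving $Y_{\infty,1} \to Y_{0,1}$. In both halves, the chain is $I \times m_1$ capped off by a meridian disk of $B_1$, as required.
\end{proof}

\section{The rank of the rolling map}

In this section, monopole Floer groups are taken over $\bK$. We prove the following.

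\begin{thm}\label{thm:rank}
The rank of $\Omega$ on $V/2V$ equals the rank of $\Phi\Psi$ on $\HFKh(K;\F_2)$.
\end{thm}

Let $\rho(M)$ denote the dimension of the $U$-torsion submodule of a module $M$. Suppose that $\psi_1 \colon M' \to M$ and $\psi_2 \colon M \to M''$ are module maps, and that $\ker\psi_2$ is finite-dimensional and $U$-torsion. Then $\dim\ker\psi_2 = \rho(M) - \rho(\im\psi_2)$. Applying the same formula to the restriction of $\psi_2$ to $\im\psi_1$ and subtracting, we obtain
\begin{equation}\label{eq:count}
\dim\frac{\ker\psi_2}{\ker\psi_2 \cap \im\psi_1}
= \rho(M) - \rho(\im\psi_1) - \rho(\im\psi_2) + \rho(\im\psi_2\psi_1).
\end{equation}

For $p \in \{1,0,\infty\}$ and $q \in \{\infty,0,-1\}$, let $P_{p,q}$ be the result of $n$-surgery on
\[
K \# Q_{p,1} \# Q_{q,-1},
\]
and let $M_{p,q} = \HM(P_{p,q})$, with no local system. Note that $P_{p,\infty} = Y_{p,1}$ and $P_{\infty,q} = Y_{q,-1}$. When $p = 0$ or $q = 0$, we write $A_1$ or $A_2$, respectively, for the action of the meridian of the corresponding 0-framed curve. Set
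\[
b = \rho(M_{\infty,\infty}) - \rho(A_1M_{0,\infty}) - \rho(A_2M_{\infty,0}) + \rho(A_1A_2M_{0,0}).
\]
The groups $H_2(P_{p,q})$ are generated by tori, so only torsion $\mathrm{Spin}^c$ structures contribute. We first compute $b$ in Heegaard Floer homology.

\begin{lem}\label{lem:HF}
There are isomorphisms of $\bK[[U]]$-modules
\[
M_{0,q} \cong M_{1,q} \oplus M_{\infty,q}, \qquad M_{p,0} \cong M_{p,\infty} \oplus M_{p,-1}.
\]
Furthermore, $b = \rk(\Phi\Psi)$.
\end{lem}

\begin{proof}
By (F4), we can work with $\HF^-$ over $\F_2$. Let $\cR = \F_2[\cU,\cV]$ and $U = \cU\cV$. For each of our knots $J$, the large surgery formula identifies $\HF^-$ of $n$-surgery on $J$ with the part of $H_*(\CFK(J))$ in Alexander gradings $-n/2 < s \le n/2$. The other Alexander gradings contain no $U$-torsion. This identification and the K\"unneth formula respect the action of $H_1$; see \cite{OS04, BLZ}.

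The complex $\cT$ of the right-handed trefoil has generators $x$, $x'$, $y$, with $\partial y = \cU x + \cV x'$. Define $j \colon \cT \to \cR$ by $j(x) = \cV$, $j(x') = \cU$, and $j(y) = 0$. The knot $Q_{0,1}$ is the knotification of the positive Hopf link, and $Q_{0,-1}$ is its mirror. Their complexes and $H_1$-actions are computed in~\cite{BLZ}. We have $\CFK(Q_{0,1}) \simeq \cT \oplus \cR$, where the generator of $H_1$ acts by $j$. Dually, $\CFK(Q_{0,-1}) \simeq \cR \oplus \cT^*$, where it acts by $j^*$. The two splittings follow.

Let $\cC$ be a reduced model of $\CFK(K)$. Then $\cC/(\cU,\cV) = \HFKh(K)$, and $\partial \equiv \cU\Phi + \cV\Psi$ modulo quadratic terms. The maps $j$ and $j^*$ induce
\[
H_*(\cC \otimes \cT) \xrightarrow{\ \psi_1\ } H_*(\cC) \xrightarrow{\ \psi_2\ } H_*(\cC \otimes \cT^*).
\]
The images of $A_1$, $A_2$, and $A_1A_2$ correspond to those of $\psi_1$, $\psi_2$, and $\psi_2\psi_1$. So $b$ is the right-hand side of~\eqref{eq:count} for these maps.

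The cones of $j$ and $j^*$ are both the Koszul complex $\cK$, with basis $1$, $e_1$, $e_2$, $e_1e_2$, where $\partial e_1 = \cU$ and $\partial e_2 = \cV$. Hence $\im\psi_1$ is the kernel of the map $\beta' \colon H_*(\cC) \to H_*(\cC \otimes \cK)$ given by $z \mapsto z \otimes 1$. Similarly, $\ker\psi_2$ is the image of the map $\alpha' \colon H_*(\cC \otimes \cK) \to H_*(\cC)$ that takes the coefficient of $e_1e_2$. By~\eqref{eq:count}, we have $b = \rk(\beta'\alpha')$.

The isomorphism $H_*(\cC \otimes \cK) \cong \HFKh(K)$ sends a cycle $z_0 + z_1e_1 + z_2e_2 + z_{12}e_1e_2$ to the reduction $\bar z_0$ of $z_0$ modulo $(\cU,\cV)$. For such a cycle,
\[
\partial z_0 = \cU z_1 + \cV z_2, \qquad \partial z_1 = \cV z_{12}.
\]
Comparing linear terms gives $\bar z_1 = \Phi\bar z_0$ and $\bar z_{12} = \Psi\bar z_1$. Thus $\beta'\alpha' = \Psi\Phi = \Phi\Psi$.
\end{proof}

We now return to monopole Floer homology, and relate $A_1$ and $A_2$ to cobordism maps. Fixing one index of $P_{p,q}$ and varying the other gives a surgery triangle
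\[
P \to P' \to P_0 \to P.
\]
The slopes are $(1,\infty,0)$ for the first index, and $(\infty,-1,0)$ for the second. The cobordism $P \to P'$ contains a closed surface $\nu$ of square $-1$. It is obtained by capping off a genus one Seifert surface of the surgery curve, chosen disjoint from all the other curves. Let $\phi$ be the map induced by this cobordism with the cycle $\nu$. Let $\iota$ and $\pi$ be the untwisted maps induced by $P' \to P_0$ and $P_0 \to P$. Finally, let $\gamma \subset P_0$ be the core of the surgery torus, so that $A_\gamma$ is $A_1$ or $A_2$.

\begin{lem}\label{lem:action}
The map $\iota$ is injective, and $\pi$ is surjective. There is an automorphism $h$ of $\HM(P_0)$, commuting with the actions of $U$ and $H_1(P_0)$, such that
\[
\iota\,\phi\,\pi\,h = uA_\gamma.
\]
\end{lem}

\begin{proof}
Let $g \colon \HM(P) \to \HM(P')$ be the untwisted map. By (F1), we have an exact sequence
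\[
0 \to \coker g \to \HM(P_0) \to \ker g \to 0.
\]
By Lemma~\ref{lem:HF}, $\HM(P_0) \cong \HM(P) \oplus \HM(P')$. Comparing ranks over $\bK[[U]]$ shows that $\im g$ is torsion. Then
\[
\rho(\HM(P_0)) \le \rho(\HM(P')) - \dim\im g + \rho(\HM(P)),
\]
which forces $g = 0$. This proves the first claim.

Let $W \colon P \to P_0$ be the cobordism $P_0 \to P$ turned around, and let $\pi'$ be its untwisted map. By (F1), the composite $P \to P' \to P_0$ is the blow-up of $W$. The group $H_2(W;\R)$ is spanned by tori in $P_0$. As $\nu^2 = -1$, the class of $\nu$ differs from plus or minus the exceptional class by such tori. So (F2) gives $\iota\phi = u\pi'$. It remains to find $h$ with $\pi'\pi h = A_\gamma$.

The cobordism inducing $\pi'\pi$ consists of a 2-handle along $\gamma$ and a 2-handle along a 0-framed meridian of $\gamma$. Attach the second handle first. Then $\pi'\pi = w_2w_0$, where
\[
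w_0 \colon \HM(P_0) \to \HM(P_0 \# (S^1 \times S^2))
\]
is induced by a 0-framed unknot. Let $w_1$ be the 1-handle map with the same source and target, and let $e$ generate $H_1(S^1 \times S^2)$. The handle along $\gamma$ cancels this 1-handle, and makes $e$ homologous to $\pm\gamma$. Hence $w_2A_ew_1 = A_\gamma$.

In the surgery triangle of the 0-framed unknot, $w_0$ is followed by a map $\bar w$ induced by a 2-handle along $e$. The composite $\bar w w_1$ is an isomorphism, and $w_3w_0 = 1$ for the 3-handle map $w_3$. It follows that $w_0$ and $w_1$ are injective, and that their target is $\im w_0 \oplus \im w_1$. The curve $e$ is null-homologous in the cobordisms of $w_0$ and $\bar w$, so $A_ew_0 = 0$ and $\bar wA_e = 0$. By exactness,
\[
A_ew_1 = w_0h, \quad \text{where } h = w_3A_ew_1.
\]
Therefore $\ker A_e = \im w_0 \oplus w_1(\ker h)$ and $\im A_e = w_0(\im h)$. But $\ker A_e = \im A_e$, by (F4) and the formula for $\HF^-$ of a connected sum with $S^1 \times S^2$. So $h$ is bijective. It commutes with the actions by its definition, and $\pi'\pi h = w_2A_ew_1 = A_\gamma$.
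\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
We write $\iota_i$, $\phi_i$, and $\pi_i$ for the above maps when the $i$-th index varies. Consider
\[
M_{1,\infty} \xrightarrow{\ \phi_1\ } M_{\infty,\infty} \xrightarrow{\ \phi_2\ } M_{\infty,-1}.
\]
Apply (F1) to $B_1$, with the local system $\Gamma_{m_1}$. The curve $m_1$ bounds in each of the rational homology spheres $Y_{1,1}$, $S^3_n(K)$, and $Y_{-1,-1}$. Capping off $I \times m_1$ at both ends of a cobordism between them gives the class $\pm\nu$, and we orient $\nu$ to make the sign positive. So exactness gives
\[
\ker\beta = \im\phi_1, \qquad \im\alpha = \ker\phi_2.
\]
In particular, $\ker\phi_2$ is finite-dimensional, and hence $U$-torsion. By Lemma~\ref{lem:free} and Proposition~\ref{prop:factor}, the rank of $\Omega$ on $V/2V$ is that of $\beta\alpha$ over $\bK$. By~\eqref{eq:count}, this equals
\[
\rho(M_{\infty,\infty}) - \rho(\im\phi_1) - \rho(\im\phi_2) + \rho(\im\phi_2\phi_1).
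\]

Lemma~\ref{lem:action} gives $\im\phi_1 \cong A_1M_{0,\infty}$ and $\im\phi_2 \cong A_2M_{\infty,0}$. Since $h$ preserves $\im A_1$, it also shows that $A_2A_1M_{0,0}$ is the image of
\[
(\iota_2\phi_2\pi_2)(\iota_1\phi_1\pi_1) = \iota_2\iota_1\,\phi_2\phi_1\,\pi_1\pi_2.
\]
Here we reordered handles belonging to different indices, which are disjoint, as are their cycles $\nu$. The maps $\iota_i$ are injective and the maps $\pi_i$ are surjective, so $A_1A_2M_{0,0} \cong \im\phi_2\phi_1$. Hence the rank of $\Omega$ is $b$, and the result follows from Lemma~\ref{lem:HF}.
\end{proof}

\begin{cor}\label{cor:order}
If $K$ satisfies \eqref{eq:star}, then no non-zero power of $r_*$ is a scalar on $V \otimes \bL$.
\end{cor}

\begin{proof}
Modulo $2$, the map $\Omega$ is non-zero by Theorem~\ref{thm:rank}, and has square zero. So $\Omega$ is not a scalar. As $\bL$ has characteristic zero, neither is $1 + l\,\Omega$ for $l \neq 0$.
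\end{proof}

\section{Exotic slice disks and infinite order corks}

To apply Corollary~\ref{cor:order}, we embed $C(H)$ in a cobordism from $Y$ to itself that induces a non-zero scalar. Until the end of Proposition~\ref{prop:extend}, $H$ is either an $m$-framed 2-handle with $m < 0$, or the tower $H_k$ with positive kinks. In the second case, $H_S$ denotes $H_{k,S}$. In the first case, we set $H_S = H$.

Identify a neighborhood of $\{1/2\} \times F$ in $I \times Y$ with $F \times D^2$. Let $G_H$ be obtained by attaching $H$ to $F \times D^2$ along a copy of the $S^1$ factor of $F = S^1 \times m_2$, with the product framing. For a closed 4-manifold $X$ and a class $\xi \in H_2(X;\R)$, we write
\[
\mathfrak{m}(X,\xi) = \sum_{\mathfrak{s}} \mathit{SW}_X(\mathfrak{s})\,t^{\langle c_1(\mathfrak{s}),\xi\rangle}.
\]

\begin{lem}\label{lem:embed}
There are a closed 4-manifold $X \supset G_H$ with $b_2^+(X) > 1$, and a real 2-cycle $\xi$ that meets $G_H$ in a single normal disk of $F$ disjoint from $H$, with the following property. If $X_S$ is obtained from $X$ by replacing $H$ with $H_S$, then $\mathfrak{m}(X_S,\xi) \neq 0$ for every $S$.
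\end{lem}

\begin{proof}
View $F \times D^2$ as the disk cotangent bundle of $F$. This is a Stein domain, with contact form $\cos\theta\,dx + \sin\theta\,dy$ on its boundary. The attaching circle $\{y = 0,\ \theta = \pi/2\}$ is Legendrian, and its contact framing is the product framing. So $\mathit{tb} = 0$, and the Stein structure extends over a 2-handle with any negative framing.

It also extends over $H_k$, as in \cite[Section~3]{Gompf98}. Indeed, a kinky handle with one positive kink is built from a 1-handle and a 2-handle. The attaching circle of the 2-handle has a Legendrian representative with $\mathit{tb} = 2$, which allows the framing $0$. The circle to which the next level is attached again has $\mathit{tb} = 0$.

Attach a further Stein 2-handle along a normal circle of $F$. In the case of $H_k$, also attach one along a meridian of $\Delta_k$. By Lisca and Mati\'c~\cite{LM}, the resulting Stein domain embeds in a minimal surface $X$ of general type with $b_2^+ > 1$. The only non-zero Seiberg--Witten invariants of $X$ are those of the canonical $\mathrm{Spin}^c$ structure and its conjugate, and they equal $\pm 1$; see \cite[Chapter~7]{Morgan}.

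The canonical class $K_X$ is non-torsion. So is $[F]$, because $F$ meets a sphere once. We can therefore choose $\xi$ with $\xi \cdot F = 1$ and $K_X \cdot \xi \neq 0$, and then $\mathfrak{m}(X,\xi) \neq 0$. Since $H_2(G_H)$ is generated by $F$, the class $\xi$ has a representative that meets $G_H$ as claimed.

Finally, the meridian of $\Delta_k$ is null-homotopic in $X$. Replacing its neighborhood with the exterior of $S$ amounts to taking the connected sum with $S^4$ or with the Gluck twist of $S$. Connected sum with a homotopy 4-sphere does not change the Seiberg--Witten invariants.
\end{proof}

\begin{prop}\label{prop:extend}
Suppose that $K$ satisfies \eqref{eq:star}. If there is a diffeomorphism $C(H_S) \to C(H_{S'})$ that restricts to $f^l$ on the boundary, then $l = 0$.
\end{prop}

\begin{proof}
Let $Z_S$ be the fiber sum of $I \times Y$ and $X_S$ along $F$, glued so as to match the $S^1$ factors of $F$ and the normal circles. The chains $I \times m_1$ and $\xi$ each meet $F \times D^2$ in a normal disk, so they fit together to form a chain $\nu$ in $Z_S$.

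By (F3)(a), the relative invariant of $X_S \setminus (F \times D^2)$ is $c_S$ times that of $T^2 \times D^2$, for some $c_S \in \cO$. Pairing it with the invariant of $F \times D^2$ gives $\mathfrak{m}(X_S,\xi)$, so $c_S \neq 0$. Gluing $T^2 \times D^2$ into the complement of $F \times D^2$ in $I \times Y$ gives back $I \times Y$. Hence $(Z_S,\nu)$ induces multiplication by $\pm c_S$ on $V$.

Choose an arc in $\Sigma$ from $\partial\Sigma$ to a collar of $m_2$ that avoids $m_1$. Its product with $S^1$ is an annulus in $\{1/2\} \times Y$, which joins $\mu$ to the attaching circle of $H_S$ and matches their product framings. The union of $I \times E$, a neighborhood of this annulus, and $H_S$ is a copy of $C(H_S)$ in $Z_S$. It is disjoint from $\nu$, and its complement does not depend on $S$.

Extend the given diffeomorphism by the identity over this complement. We obtain a diffeomorphism $Z_S \to Z_{S'}$ that preserves $\nu$, is the identity on the incoming end, and is $r^l$ on the outgoing end. It follows that $c_S\,r_*^l = \pm c_{S'}$. So $r_*^l$ is a scalar, and $l = 0$ by Corollary~\ref{cor:order}.
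\end{proof}

Reversing the orientation of $C(H)$ replaces $K$ with its mirror, and changes the sign of the framing $m$ and of all the kinks. Condition~\eqref{eq:star} is invariant under mirroring, which dualizes the knot Floer complex. So Proposition~\ref{prop:extend} also holds for $m > 0$ and for negative kinks. Together with Lemma~\ref{lem:top}, it gives our two main results.

\begin{thm}\label{thm:disks}
Let $K$ be a knot such that $\Phi\Psi \neq 0$ on $\HFKh(K;\F_2)$ and $\HFKh(K;\Z)$ has no 2-torsion, and let $k \ge 1$. Then the slice disks $\Wh^k(D_l)$ of $\Wh^k(-K \# K)$, for $l \in \Z$, are topologically isotopic and have diffeomorphic complements, but no two of them are stably isotopic. The last statement also holds for $k = 0$.
\end{thm}

\begin{thm}\label{thm:corks}
Let $K$ be as in Theorem~\ref{thm:disks}, and let $m \neq 0$. Then no non-zero power of $f$ extends to a diffeomorphism of $C(K,m)$.
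\end{thm}

\begin{cor}\label{cor:examples}
The conclusions of Theorems~\ref{thm:disks} and~\ref{thm:corks} hold if
\begin{enumerate}
\item $K$ is alternating and is not a torus knot, or
\item $K$ is a connected sum of two or more non-trivial knots, each of which is alternating or a torus knot.
\end{enumerate}
Here the unknot counts as a torus knot. In particular, for alternating $K$, the pair $(C(K,\pm 1),f)$ is an infinite order cork if and only if $K$ is not a torus knot.
\end{cor}

\begin{proof}
The integral knot Floer homology of alternating knots and of torus knots is free \cite{OS03, OS05}. By the K\"unneth formula, so is that of their connected sums. It remains to check that $\Phi\Psi \neq 0$.

If $K$ is alternating, then $\CFK(K)$ is the sum of one staircase and some squares, all with arrows of length one \cite[Lemma~7]{Petkova}. The map $\Phi\Psi$ is non-zero on each square. If there are no squares, then every coefficient of the Alexander polynomial has absolute value at most one. This forces $K$ to be a torus knot, by \cite[Proposition~4.1]{OS05}.

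For (2), the maps $\Phi$ and $\Psi$ are non-zero on each summand. For an alternating knot, this follows from the above description. For a torus knot, the first and last steps of the staircase have length one. On a connected sum, we have $\Phi = \Phi \otimes 1 + 1 \otimes \Phi$, and similarly for $\Psi$. So $\Phi$ and $\Psi$ stay non-zero under connected sums. Moreover, the component of $\Phi\Psi$ that raises the Alexander grading in the first factor is $\Phi \otimes \Psi$, which is non-zero.

Finally, if $K$ is a torus knot, then $f$ extends over $C(K,\pm 1)$ by~\cite{RR}; see \cite[Section~1]{Gompf17}.
\end{proof}

\begin{thebibliography}{GHKP}

\bibitem[BLZ]{BLZ} M. Borodzik, B. Liu, and I. Zemke, \emph{Heegaard Floer homology and plane curves with non-cuspidal singularities}, arXiv:2104.13709.

\bibitem[CP]{CP} A. Conway and M. Powell, \emph{Characterisation of homotopy ribbon discs}, Adv. Math. 391 (2021).

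\bibitem[DMZ]{DMZ} I. Dai, A. Mallick, and I. Zemke, \emph{Gompf's cork and Heegaard Floer homology}, arXiv:2312.08258.

\bibitem[Go98]{Gompf98} R. Gompf, \emph{Handlebody construction of Stein surfaces}, Ann. of Math. 148 (1998).

\bibitem[Go17]{Gompf17} R. Gompf, \emph{Infinite order corks}, Geom. Topol. 21 (2017).

\bibitem[GS]{GS} R. Gompf and A. Stipsicz, \emph{4-manifolds and Kirby calculus}, Amer. Math. Soc., 1999.

\bibitem[GHKP]{GHKP} G. Guth, K. Hayden, S. Kang, and J. Park, \emph{Doubled disks and satellite surfaces}, arXiv:2310.19713.

\bibitem[JZ]{JZ} A. Juh\'asz and I. Zemke, \emph{Distinguishing slice disks using knot Floer homology}, arXiv:1804.09589.

\bibitem[KM07]{KM07} P. Kronheimer and T. Mrowka, \emph{Monopoles and three-manifolds}, Cambridge Univ. Press, 2007.

\bibitem[KM10]{KM10} P. Kronheimer and T. Mrowka, \emph{Knots, sutures, and excision}, J. Differential Geom. 84 (2010).

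\bibitem[KMOS]{KMOS} P. Kronheimer, T. Mrowka, P. Ozsv\'ath, and Z. Szab\'o, \emph{Monopoles and lens space surgeries}, Ann. of Math. 165 (2007).

\bibitem[KLT]{KLT} \c{C}. Kutluhan, Y.-J. Lee, and C. Taubes, \emph{HF=HM, I--V}, Geom. Topol. 24 (2020).

\bibitem[LM]{LM} P. Lisca and G. Mati\'c, \emph{Tight contact structures and Seiberg--Witten invariants}, Invent. Math. 129 (1997).

\bibitem[MM]{MM} J. Meier and A. N. Miller, \emph{Slice disks modulo local knotting}, arXiv:2503.09870.

\bibitem[MP]{MP} A. N. Miller and M. Powell, \emph{Stabilization distance between surfaces}, Enseign. Math. 65 (2019).

\bibitem[Mo]{Morgan} J. Morgan, \emph{The Seiberg--Witten equations and applications to the topology of smooth four-manifolds}, Princeton Univ. Press, 1996.

\bibitem[MMS]{MMS} J. Morgan, T. Mrowka, and Z. Szab\'o, \emph{Product formulas along $T^3$ for Seiberg--Witten invariants}, Math. Res. Lett. 4 (1997).

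\bibitem[OS03]{OS03} P. Ozsv\'ath and Z. Szab\'o, \emph{Heegaard Floer homology and alternating knots}, Geom. Topol. 7 (2003).

\bibitem[OS04]{OS04} P. Ozsv\'ath and Z. Szab\'o, \emph{Holomorphic disks and knot invariants}, Adv. Math. 186 (2004).

\bibitem[OS05]{OS05} P. Ozsv\'ath and Z. Szab\'o, \emph{On knot Floer homology and lens space surgeries}, Topology 44 (2005).

\bibitem[Pe]{Petkova} I. Petkova, \emph{Cables of thin knots and bordered Heegaard Floer homology}, Quantum Topol. 4 (2013).

\bibitem[RR]{RR} A. Ray and D. Ruberman, \emph{Four-dimensional analogues of Dehn's lemma}, J. Lond. Math. Soc. 96 (2017).

\bibitem[Sa]{Sarkar} S. Sarkar, \emph{Moving basepoints and the induced automorphisms of link Floer homology}, Algebr. Geom. Topol. 15 (2015).

\bibitem[St]{Steinberg} R. Steinberg, \emph{Some consequences of the elementary relations in $\mathrm{SL}_n$}, Contemp. Math. 45 (1985).

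\end{thebibliography}

\end{document}
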